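\documentclass[oneside,english]{amsart}
\usepackage{amsthm}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\CG}{\mathbb{C}G}

\begin{document}

\title{Closability, Thin Exhaustions, and $\ell^{p}$-Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An increasing sequence of closed, translation invariant subspaces of
$\ell^{p}(G)$ with dense union is called a \emph{thin exhaustion} if some
nonzero closed invariant subspace meets each of its terms trivially.
Gaboriau asked whether such sequences can be ruled out, as they can for
$p=2$. We relate this question to closability of linear
transformations, and we show that, for $1\le p<\infty$, thin exhaustions
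exist precisely when the group $G$ is infinite and $p\notin\{1,2\}$. For
$p>2$ this proves a conjecture of Monod and Petersen. Gaboriau's question
was regarded as a route to Gromov's problem on the vanishing of the reduced
$\ell^{p}$-cohomology of amenable groups. By a separate argument we solve
that problem in degree one: the first reduced $\ell^{p}$-cohomology of every
finitely generated amenable group vanishes for all $1<p<\infty$.
\end{abstract}

\maketitle

\section{Introduction\label{sec:intro}}

One of the best known applications of the Murray--von Neumann dimension is
the theorem of Cheeger and Gromov \cite{CG} that the reduced
$\ell^{2}$-cohomology of an infinite amenable group vanishes. Gromov
\cite[Section 8.A]{Gromov} asked whether the same is true of
$\ell^{p}$-cohomology for $1<p<\infty$. This problem has been one motive for
the search for a dimension theory on $\ell^{p}(G)$; see \cite{Go-dim,Hayes}.

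A test for any such theory was proposed by Gaboriau
\cite[Question 1.1]{Go-dim}. Let $E_{1}\subset E_{2}\subset\cdots$ be closed
subspaces of $\ell^{p}(G)$, invariant under left translations, whose union
is dense. Must every nonzero closed invariant subspace $F$ have a nonzero
intersection with some $E_{n}$? For $p=2$ a comparison of dimensions shows
that it must. Monod and Petersen \cite{MP} found counterexamples for $p>2$
when $G$ has an infinite elementary amenable subgroup. Their proof passes to
an infinite abelian subgroup and uses singular measures on its dual, so it
does not apply to groups whose abelian subgroups are all finite. They
conjectured that counterexamples exist for every infinite group and every
$p>2$.

We answer Gaboriau's question for all groups and all $1\le p<\infty$. The
answer is affirmative if $G$ is finite or $p\in\{1,2\}$, and negative in
every other case (Theorem \ref{thm:main}). In particular, the conjecture of
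Monod and Petersen is true. For a large class of groups we find two
sequences $E_{n}$ and $F_{n}$, both with dense union, such that
$E_{n}\cap F_{n}=\{0\}$ for every $n$.

The range $1<p<2$ calls for a comment. An affirmative answer for amenable
groups and $1\le p\le2$ is asserted in \cite{Go-dim} (we refer to the arXiv
text), and the assertion is repeated in \cite{MP}. For $1<p<2$ it is
incompatible with our theorem, already when $G=\mathbb{Z}$. We have not
traced the discrepancy to a particular step of \cite{Go-dim}, and we use no
result of that paper. Our proof for $\mathbb{Z}$ consists of Lemmas
\ref{lem:gauge}, \ref{lem:quotient}, \ref{lem:correction} and Propositions
\ref{pro:abelian}, \ref{pro:system}, none of which depends on an outside
result.

Gaboriau's question is related to the work of Bercovici, Douglas, Foias, and Pearcy
\cite{BDFP} on the \emph{closability property} of operator algebras. They
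establish closability by representing a commuting linear transformation as a
quotient $B^{-1}A$ with $B$ injective. They disprove it by exhibiting two
invariant linear manifolds which intersect trivially although their closures
do not. Our construction can be expressed in these terms. We construct an increasing sequence
of quotients $B_{n}^{-1}A_{n}$ of convolution operators on $\ell^{p}(G)$.
Each of them is closed, but their union vanishes on one dense manifold and
is the identity on another. The kernels of these quotients answer Gaboriau's
question.

As explained in \cite{MP}, an affirmative answer would have been an
important step towards Gromov's problem. That route is thus unavailable for
all $p\in(1,\infty)\setminus\{2\}$. We show that in degree one it is not
needed: the first reduced $\ell^{p}$-cohomology of a finitely generated
amenable group vanishes for all $1<p<\infty$ (Theorem \ref{thm:gromov}).
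This was known for a class containing the polycyclic groups \cite{Tessera},
for Liouville groups, and for all amenable groups when $p\le2$
\cite{Go-bdry}. We know of no earlier proof of the general case. We prove
nothing about higher degrees.

Section \ref{sec:prelim} fixes the notation. In Section \ref{sec:clos} we
relate Gaboriau's question to closability and reduce it to a system of
convolution equations. Section \ref{sec:disp} supplies approximate
factorizations of the identity, first for abelian groups and then for groups
with infinite conjugacy classes. These are used in Section \ref{sec:eq} to
solve the system. Section \ref{sec:amen}, which is independent of the
preceding ones, treats cohomology in degree one.

The successive corrections in Section \ref{sec:eq} follow the method of
S.~Brown \cite{Brown}, as developed in the theory of dual algebras
\cite{BFP}. The main outside results we need are Saeki's theorem on
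convolution \cite{Saeki}, a covering lemma of B.~H. Neumann \cite{Neumann},
and the isoperimetric inequality of Coulhon and Saloff-Coste \cite{CSC}.

\section{Preliminaries\label{sec:prelim}}

Throughout, $G$ is a discrete group with identity $e$. The point mass at
$t\in G$ is denoted $\delta_{t}$, and $\delta=\delta_{e}$. We write $\CG$
for the algebra of finitely supported complex functions under the
convolution
\[
(f*g)(t)=\sum_{u\in G}f(u)g(u^{-1}t).
\]
If $\check{f}(t)=f(t^{-1})$, then $(f*g)^{\vee}=\check{g}*\check{f}$. Unless
stated otherwise, $1<p<\infty$ and $q=p/(p-1)$. We have
\begin{equation}
\|f*g\|_{\infty}\le\|f\|_{p}\|g\|_{q},\qquad
\|a*f*b\|_{p}\le\|a\|_{1}\|f\|_{p}\|b\|_{1}.\label{eq:young}
\end{equation}
Associativity of convolution is used only when at least two of the three
factors have finite support.

An \emph{invariant subspace} of $\ell^{p}(G)$ is a closed subspace invariant
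under the left translations $h\mapsto\delta_{t}*h$. It is then also
invariant for the algebra $\mathcal{W}_{p}(G)$ which these translations
generate in the weak operator topology. The only invariant subspace
containing $\delta$ is $\ell^{p}(G)$.

Errors will be measured by the following variant of the norm of the
Fig\`a-Talamanca--Herz algebra \cite{Herz}. For $h\in\CG$ set
\[
\nu_{p}(h)=\inf\Big\{\sum_{\alpha}\big(\|f_{\alpha}\|_{p}
\|g_{\alpha}\|_{q}\big)^{1/2}:h=\sum_{\alpha}f_{\alpha}*g_{\alpha}\Big\},
\]
where the sums are finite and $f_{\alpha},g_{\alpha}\in\CG$.

\begin{lem}\label{lem:gauge}
For $a,b,h,k\in\CG$ we have
\begin{enumerate}
\item $\nu_{p}(h\pm k)\le\nu_{p}(h)+\nu_{p}(k)$;
\item $\|h\|_{\infty}\le\nu_{p}(h)^{2}\le\min\{\|h\|_{p},\|h\|_{q}\}$;
\item $\nu_{p}(a*h*b)\le(\|a\|_{1}\|b\|_{1})^{1/2}\nu_{p}(h)$;
\item $\nu_{q}(\check{h})=\nu_{p}(h)$.
\end{enumerate}
\end{lem}

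\begin{proof}
Parts (1) and (4) follow from the definition. Part (3) and the first
inequality in (2) follow from (\ref{eq:young}). For the second inequality in
(2), write $h=h*\delta=\delta*h$.
\end{proof}

A group is \emph{ICC} if it is infinite and each of its elements other than
$e$ has an infinite conjugacy class. The following dichotomy is standard.

\begin{lem}\label{lem:dichotomy}
An infinite group $G$ either has an infinite abelian subgroup, or has a
finite normal subgroup $Z$ such that $G/Z$ is ICC.
\end{lem}

\begin{proof}
The elements with finite conjugacy class form a normal subgroup $Z$. If $Z$
is finite and $tZ$ has finitely many conjugates in $G/Z$, then $t$ has
finitely many conjugates, so $t\in Z$. Thus $G/Z$ is ICC. If $Z$ is
infinite, the centralizer of any finite subset of $Z$ has finite index in
$G$, and so contains infinitely many elements of $Z$. We can then select
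inductively infinitely many distinct commuting elements of $Z$.
\end{proof}

Two published results are needed in Section \ref{sec:disp}. The first is
Neumann's lemma \cite{Neumann}: a group is not the union of finitely many
cosets of subgroups of infinite index. The second is the discrete case of
Saeki's theorem \cite{Saeki}: if $1<p<\infty$ and $\ell^{p}(G)$ is closed
under convolution, then $G$ is finite. By monotone convergence, it implies
that for infinite $G$
\begin{equation}
\sup\{\|f*g\|_{p}:f,g\in\CG,\ f,g\ge0,\ \|f\|_{p}=\|g\|_{p}=1\}=\infty.
\label{eq:saeki}
\end{equation}

\section{Exhaustions and the Closability Property\label{sec:clos}}

We use the terminology of \cite{MP}.

\begin{defn}
Let $1\le p<\infty$. An \emph{exhaustion} of $\ell^{p}(G)$ is an increasing
sequence $(E_{n})$ of invariant subspaces with dense union. It is
\emph{thin} if there is an invariant subspace $F\ne\{0\}$ such that
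$E_{n}\cap F=\{0\}$ for all $n$.
\end{defn}

Following \cite{BDFP}, a linear transformation $X$ \emph{commutes} with an
algebra $\mathcal{A}$ of operators if its domain $\mathcal{D}(X)$ is
invariant for $\mathcal{A}$ and $XTh=TXh$ for $T\in\mathcal{A}$ and
$h\in\mathcal{D}(X)$. The algebra has the \emph{closability property} if all
densely defined transformations commuting with it are closable. The argument
of \cite[Lemma 3.4]{BDFP} gives the link between the two notions.

\begin{lem}\label{lem:link}
If $\ell^{p}(G)$ has a thin exhaustion, then $\mathcal{W}_{p}(G)$ does not
have the closability property.
\end{lem}

\begin{proof}
With $E_{n}$ and $F$ as in the definition, put $X(h+k)=k$ for
$h\in\bigcup_{n}E_{n}$ and $k\in F$. This is a well-defined, densely defined
transformation commuting with $\mathcal{W}_{p}(G)$. Take a nonzero $k\in F$
and vectors $h_{j}\in\bigcup_{n}E_{n}$ converging to $k$. Then
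$k-h_{j}\to0$, while $X(k-h_{j})=k$ for all $j$.
\end{proof}

We record the familiar cases in which there is no thin exhaustion.

\begin{prop}\label{pro:positive}
If $G$ is finite, or if $p\in\{1,2\}$, then no exhaustion of $\ell^{p}(G)$
is thin.
\end{prop}

\begin{proof}
If $G$ is finite, some $E_{n}$ is the whole space. The same is true if
$p=1$, because some $E_{n}$ contains a vector $x$ with
$\|x-\delta\|_{1}<1$, this vector is invertible in $\ell^{1}(G)$, and
$E_{n}$ is a left ideal. If $p=2$, the orthogonal projections onto invariant
subspaces belong to a von Neumann algebra with the faithful normal trace
$\tau(P)=\langle P\delta,\delta\rangle$. The relation $E_{n}\cap F=\{0\}$
gives $\tau(P_{F})\le1-\tau(P_{E_{n}})$, and the right side tends to zero.
\end{proof}

The transformation in Lemma \ref{lem:link} is not closable, but its
restriction to each $E_{n}+F$ is closed. To produce a thin exhaustion we
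must therefore build a nonclosable transformation out of closed pones. In the next lemma these are written as quotients, like those in \cite[Proposition 4.6]{BDFP}.

\begin{lem}\label{lem:quotient}
Assume that $x_{n},z_{n}\in\ell^{p}(G)$ and $a_{n},b_{n}\in\ell^{q}(G)$,
$n\ge1$, satisfy
\begin{enumerate}
\item $x_{k}*b_{n}=0$ and $z_{k}*a_{n}=0$ whenever $k\le n$;
\item $x_{n}\to\delta$ and $z_{n}\to\delta$ in $\ell^{p}(G)$;
\item $a_{n}+b_{n}\to\delta$ in $\ell^{q}(G)$.
\end{enumerate}
Then $\ell^{p}(G)$ has exhaustions $(E_{k})$ and $(F_{k})$ such that
$E_{k}\cap F_{k}=\{0\}$ for all $k$.
\end{lem}

\begin{proof}
Define maps from $\ell^{p}(G)$ to a product of copies of $\ell^{\infty}(G)$
by
\[
A_{k}h=(h*b_{n})_{n\ge k},\qquad B_{k}h=(h*(a_{n}+b_{n}))_{n\ge k}.
\]
They are continuous by (\ref{eq:young}), and they commute with left
translations. By (3), $h*(a_{n}+b_{n})\to h$ uniformly, so $B_{k}$ is
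injective. Hence $\{(h,h'):A_{k}h=B_{k}h'\}$ is the graph of a closed linear
transformation $X_{k}=B_{k}^{-1}A_{k}$ on $\ell^{p}(G)$. This transformation
commutes with left translations, and $X_{k}\subset X_{k+1}$. The spaces
\begin{align*}
E_{k}&=\ker X_{k}=\{h:h*b_{n}=0\text{ for all }n\ge k\},\\
F_{k}&=\ker(I-X_{k})=\{h:h*a_{n}=0\text{ for all }n\ge k\}
\end{align*}
are therefore increasing sequences of invariant subspaces, and
$E_{k}\cap F_{k}=\{0\}$. By (1) we have $x_{k}\in E_{k}$ and
$z_{k}\in F_{k}$. By (2) the closures of both unions contain $\delta$, so
both unions are dense.
\end{proof}

\section{Dispersive Groups\label{sec:disp}}

In this section $1<p<2<q$ and $\nu=\nu_{p}$. We look for approximate
factorizations $\gamma*\beta\approx\delta$ whose factors have norm one, yet
interact very little with functions chosen beforehand.

\begin{defn}\label{def:disp}
The group $G$ is \emph{$p$-dispersive} if, for every finite set $S\subset G$
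and every $\varepsilon>0$, there exist $w,\gamma,\beta\in\CG$ such that
\begin{enumerate}
\item $\|f*\gamma\|_{p}=\|f\|_{p}$ and $\|\beta*f\|_{q}=\|f\|_{q}$ for all
$f$ supported in $S$;
\item each of the numbers $\|w-\delta\|_{p}$, $\nu(\gamma)$, $\nu(w*\beta)$,
$\nu(\gamma*\beta-\delta)$ is less than $\varepsilon$.
\end{enumerate}
\end{defn}

We may always enlarge $S$ so that $e\in S=S^{-1}$, and we do so. For abelian
groups one can take $w=\delta$.

\begin{prop}\label{pro:abelian}
Every infinite abelian group is $p$-dispersive.
\end{prop}

\begin{proof}
Choose $t_{1},t_{2},\ldots\in G$ successively so that
\begin{equation}
t_{k}\notin S^{2}\cdot\{t_{1}^{n_{1}}\cdots t_{k-1}^{n_{k-1}}:
|n_{1}|,\dots,|n_{k-1}|\le2\}.\label{eq:sparse}
\end{equation}
The excluded set is finite and symmetric. The sets $St_{k}$ are pairwise
disjoint, and so are the sets $St_{k}^{-1}$.

Consider two different representations of one element of $G$ as a finite
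product $\prod t_{k}^{n_{k}}$ with $n_{k}\in\{-1,0,1\}$. At the largest
index where they differ, the exponents must be $1$ and $-1$, by
(\ref{eq:sparse}). This has two consequences. First, the products
$t_{A}=\prod_{k\in A}t_{k}$ are distinct for distinct finite sets $A$.
Second, a representation of a given element is determined by the list of its
nonzero exponents, read from the largest index down. Thus an element has at
most $2^{i}$ representations with exactly $i$ nonzero exponents.

For a large integer $N$ set
\[
\sigma_{m}=\sum_{A\subset\{1,\dots,N\},\ |A|=m}\delta_{t_{A}},\qquad
\gamma=N^{-1/p}\check{\sigma}_{1},\qquad\beta=N^{-1/q}\sigma_{1},\qquad
w=\delta.
\]
Condition (1) of Definition \ref{def:disp} holds, and
$\nu(\gamma)^{2}\le\|\gamma\|_{q}=N^{1/q-1/p}\to0$ as $N\to\infty$.

Fix $m\ge1$ and $d\in\{0,1\}$. Sorting pairs of sets according to their
intersection, we obtain
\[
\check{\sigma}_{m}*\sigma_{m+d}=\sum_{j=0}^{m}\binom{N-2j-d}{m-j}h_{j},
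\qquad h_{j}=\sum_{A,B}\delta_{t_{A}^{-1}t_{B}},
\]
where $A,B$ range over disjoint subsets of $\{1,\dots,N\}$ with $|A|=j$ and
$|B|=j+d$. Here $h_{0}=\sigma_{d}$. Since $\|h_{j}\|_{\infty}\le2^{2j+d}$
and $\|h_{j}\|_{1}\le N^{2j+d}$, we have $\|h_{j}\|_{q}=O(N^{(2j+d)/q})$.
The coefficient of $h_{j}$ divided by that of $h_{0}$ is $O(N^{-j})$.
Because $q>2$, it follows that
\begin{equation}
N^{-d/q}\bigg\|\binom{N-d}{m}^{-1}\check{\sigma}_{m}*\sigma_{m+d}
-\sigma_{d}\bigg\|_{q}=O(N^{2/q-1})\to0.\label{eq:levels}
\end{equation}
For $m=1$ and $d=0$, this says that $\|\gamma*\beta-\delta\|_{q}\to0$. For
$d=1$ it says that $\|\beta-f*g\|_{q}\to0$, where
\[
f=\check{\sigma}_{m},\qquad g=N^{-1/q}\binom{N-1}{m}^{-1}\sigma_{m+1}.
\]
Moreover,
\[
\|f\|_{p}\|g\|_{q}=N^{-1/q}\binom{N-1}{m}^{-1}\binom{N}{m}^{1/p}
\binom{N}{m+1}^{1/q}\longrightarrow\frac{(m!)^{1-1/p}}{((m+1)!)^{1/q}}
=(m+1)^{-1/q}.
\]
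Lemma \ref{lem:gauge} now gives $\nu(\gamma*\beta-\delta)\to0$ and
$\limsup_{N}\nu(\beta)\le(m+1)^{-1/(2q)}$. As $m$ is arbitrary,
$\nu(\beta)\to0$, and condition (2) holds for large $N$.
\end{proof}

In a general group there may be no supply of commuting elements. The
function $w$ compensates for this, and the next lemma provides it.

\begin{lem}\label{lem:eigen}
Let $G$ be infinite and $\varepsilon>0$. There exist $w,\beta_{0}\in\CG$
with $\|w-\delta\|_{p}<\varepsilon$, $\|\beta_{0}\|_{q}=1$, and
$\|w*\beta_{0}\|_{q}<\varepsilon^{2}$.
\end{lem}

\begin{proof}
By (\ref{eq:saeki}), there are nonnegative $f,g\in\CG$ with
$\|f\|_{p}=\|g\|_{p}=1$ and $K=\|f*g\|_{p}>4/\varepsilon^{2}$. Put
$\zeta=f+g$. For nonnegative $a,b\in\CG$ we have
$\|a*b\|_{p}\ge\|a\|_{p}\|b\|_{p}$, since
$(\sum c_{i})^{p}\ge\sum c_{i}^{p}$ for $c_{i}\ge0$. As
$\zeta*\zeta\ge f*g$, we deduce that
\[
\|\zeta^{*2n}\|_{p}\ge\|(f*g)^{*n}\|_{p}\ge K^{n},\quad n\ge1.
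\]
Thus the operator $h\mapsto\zeta*h$ on $\ell^{p}(G)$ has spectral radius at
least $\sqrt{K}$. The same is true of its transpose, which is the operator
$h\mapsto\check{\zeta}*h$ on $\ell^{q}(G)$. A point $\lambda$ of largest
modulus in the spectrum of the transpose is an approximate eigenvalue. Set
$w=\delta-\lambda^{-1}\check{\zeta}$. Then
$\|w-\delta\|_{p}\le2/\sqrt{K}<\varepsilon$, and we can take for $\beta_{0}$
a finitely supported approximate eigenvector.
\end{proof}

\begin{prop}\label{pro:icc}
Every ICC group is $p$-dispersive.
\end{prop}

\begin{proof}
Take $w$ and $\beta_{0}$ from Lemma \ref{lem:eigen}. Let $B$ be a finite set
containing the supports of $\beta_{0}$ and $w*\beta_{0}$, and set
$C=B^{-1}B$. Define
$\gamma_{0}(t)=\overline{\beta_{0}(t^{-1})}\,|\beta_{0}(t^{-1})|^{q-2}$ and
$\varphi=\gamma_{0}*\beta_{0}$. Then $\|\gamma_{0}\|_{p}=1$, $\varphi$ is
supported in $C$, and $\varphi(e)=1$.

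Choose $t_{1},t_{2},\ldots\in G$ successively, so that for every $n$
\begin{enumerate}
\item[(a)] $t_{n}\notin Ct_{k}S^{2}$ for $k<n$;
\item[(b)] $t_{n}^{-1}ct_{n}\notin S^{2}\cup\{t_{k}^{-1}ct_{k}:k<n\}$ for
$c\in C\setminus\{e\}$;
\item[(c)] $t_{k}^{-1}ct_{n}\notin\{t_{i}^{-1}ct_{j}:i<j<n\}$ for $c\in C$
and $k<n$.
\end{enumerate}
Conditions (a) and (c) exclude finitely many values of $t_{n}$. Condition
(b) excludes finitely many cosets of the centralizers of elements
$c\ne e$, and these centralizers have infinite index. The choice is
therefore possible by Neumann's lemma. Set
\[
\beta=N^{-1/q}\sum_{k=1}^{N}\beta_{0}*\delta_{t_{k}},\qquad
\gamma=N^{-1/p}\sum_{k=1}^{N}\delta_{t_{k}^{-1}}*\gamma_{0}.
\]

By (a) and (b), the map $(b,k,s)\mapsto bt_{k}s$ is injective on
$B\times\{1,\dots,N\}\times S$. Taking inverses, we see that
$(s,k,b)\mapsto st_{k}^{-1}b^{-1}$ is injective as well. This proves
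condition (1) of Definition \ref{def:disp}, together with the relations
\[
\|w*\beta\|_{q}=\|w*\beta_{0}\|_{q}<\varepsilon^{2},\qquad
\|\gamma\|_{q}=N^{1/q-1/p}\|\gamma_{0}\|_{q}.
\]
Next we have
\[
\gamma*\beta-\delta=\frac{1}{N}\sum_{c\in C\setminus\{e\}}\varphi(c)
\sum_{k}\delta_{t_{k}^{-1}ct_{k}}+\frac{1}{N}\sum_{c\in C}\varphi(c)
\sum_{k\ne l}\delta_{t_{k}^{-1}ct_{l}}.
\]
For fixed $c\ne e$, the elements $t_{k}^{-1}ct_{k}$ are distinct by (b). For
fixed $c\in C$, the elements $t_{k}^{-1}ct_{l}$ with $k<l$ are distinct by
(a) and (c). So are those with $k>l$, because their inverses are
$t_{l}^{-1}c^{-1}t_{k}$ and $C=C^{-1}$. Hence
\[
\|\gamma*\beta-\delta\|_{q}\le\|\varphi\|_{1}\big(N^{1/q-1}+2N^{2/q-1}\big).
\]
Condition (2) follows for large $N$ from Lemma \ref{lem:gauge}(2).
\end{proof}

\section{Convolution Equations and Thin Exhaustions\label{sec:eq}}

We now allow any $p\in(1,\infty)\setminus\{2\}$, and we write $\nu=\nu_{p}$.
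The first lemma shows that the entries of a matrix of products can be
adjusted independently of one another.

\begin{lem}\label{lem:correction}
Let $G$ be infinite abelian or ICC, and let $u_{1},\dots,u_{m}$ and
$v_{1},\dots,v_{n}$ belong to $\CG$. For each pair $(k,l)$ let
$h_{kl}=\sum_{\alpha}f_{kl\alpha}*g_{kl\alpha}$ be a finite, possibly empty,
sum with $f_{kl\alpha},g_{kl\alpha}\in\CG$. For every $\varepsilon>0$ there
exist $u_{k}',v_{l}'\in\CG$ such that, for all $k$ and $l$,
\begin{gather*}
\|u_{k}'-u_{k}\|_{p}<\varepsilon+\sum_{l,\alpha}\|f_{kl\alpha}\|_{p},\qquad
\|v_{l}'-v_{l}\|_{q}<\varepsilon+\sum_{k,\alpha}\|g_{kl\alpha}\|_{q},\\
\nu(u_{k}'*v_{l}'-u_{k}*v_{l}-h_{kl})<\varepsilon.
\end{gather*}
\end{lem}

\begin{proof}
The map $h\mapsto\check{h}$ reverses products and preserves the $\ell^{p}$
and $\ell^{q}$ norms. By Lemma \ref{lem:gauge}(4), it converts the statement
for $p$ into the statement for $q$, with the two families interchanged. We
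may therefore assume that $p<2$, so that $G$ is $p$-dispersive.

The three estimates add up when adjustments are made one after another. It
is thus enough to treat a single product $f*g$, in a single position
$(i,j)$. Put $f_{i}=f$, $g_{j}=g$, and $f_{k}=g_{l}=0$ for $k\ne i$,
$l\ne j$, so that $h_{kl}=f_{k}*g_{l}$. Let $M$ be the largest of the
$\ell^{1}$ norms of $f$, $g$, the $u_{k}$, and the $v_{l}$. Choose
$w,\gamma,\beta$ as in Definition \ref{def:disp}, for a set $S$ containing
the supports of $f$ and $g$, and with a number $\eta>0$ in place of
$\varepsilon$. Define
\[
u_{k}'=u_{k}*w+f_{k}*\gamma,\qquad v_{l}'=v_{l}+\beta*g_{l}.
\]
Then $\|u_{k}'-u_{k}\|_{p}\le M\eta+\|f_{k}\|_{p}$ and
$\|v_{l}'-v_{l}\|_{q}=\|g_{l}\|_{q}$. Also,
\begin{align*}
u_{k}'*v_{l}'-u_{k}*v_{l}-f_{k}*g_{l}={}&u_{k}*(w-\delta)*v_{l}
+u_{k}*(w*\beta)*g_{l}\\
&+f_{k}*\gamma*v_{l}+f_{k}*(\gamma*\beta-\delta)*g_{l}.
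\end{align*}
By Lemma \ref{lem:gauge}, the value of $\nu$ on the right side is at most
$M(\eta^{1/2}+3\eta)$. Since $M$ does not depend on $\eta$, it remains to
take $\eta$ small.
\end{proof}

\begin{prop}\label{pro:system}
If $G$ is infinite abelian or ICC, there exist sequences satisfying the
hypotheses of Lemma \ref{lem:quotient}.
\end{prop}

\begin{proof}
By a \emph{configuration of length $n$} we mean a family
$x_{k},z_{k},a_{k},b_{k}\in\CG$, $1\le k\le n$. Its \emph{defect} is
\[
\sum_{1\le k\le l\le n}\big(\nu(x_{k}*b_{l})+\nu(z_{k}*a_{l})\big).
\]
The entries $x_{k},z_{k}$ are measured in $\ell^{p}$, and they will serve as
the functions $u$ in Lemma \ref{lem:correction}. The entries $a_{k},b_{k}$
are measured in $\ell^{q}$, and they will serve as the functions $v$.

We claim that a configuration of length $n-1$ and defect less than $2^{-n}$
can be replaced by one of length $n$ and defect less than $2^{-n-1}$, in
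such a way that each old entry moves by less than $2^{-n+1}$ and
\begin{equation}
\|x_{n}-\delta\|_{p}<2^{-n+1},\qquad\|z_{n}-\delta\|_{p}<2^{-n+1},\qquad
a_{n}+b_{n}=\delta.\label{eq:birth}
\end{equation}

First we reduce the defect. Write each of the functions $-x_{k}*b_{l}$ and
$-z_{k}*a_{l}$, $k\le l<n$, as a finite sum of products $f*g$. We can do
this so that the total of all the numbers $(\|f\|_{p}\|g\|_{q})^{1/2}$ is
less than $2^{-n}$. After discarding zero terms and rescaling, we have
$\|f\|_{p}=\|g\|_{q}$ in each product. Apply Lemma \ref{lem:correction} with
these sums in the corresponding positions, and with empty sums elsewhere.
Given any $\eta>0$, we obtain a configuration of length $n-1$ and defect
less than $\eta$, each entry having moved by less than $2^{-n}$. We keep the
same letters for its entries.

Next we lengthen the configuration. Adjoin $x_{n}=z_{n}=\delta$ to the first
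family and $y=0$ to the second. Given $\tau,\varepsilon>0$, apply Lemma
\ref{lem:correction} with the product $(\tau z_{k})*(\tau^{-1}\delta)=z_{k}$
in position $(z_{k},y)$ for each $k\le n$, and with empty sums elsewhere.
The entries $x_{k},z_{k}$ move by less than
\[
\kappa=\varepsilon+\tau\sum_{k\le n}\|z_{k}\|_{p},
\]
and the entries $a_{l},b_{l}$ with $l<n$ move by less than $\varepsilon$.
Each old term of the defect increases by less than $\varepsilon$, and
\[
\nu(x_{k}'*y')<\varepsilon,\qquad\nu(z_{k}'*y'-z_{k})<\varepsilon,\qquad
k\le n.
\]
The norm of $y'$ may be large, but we need no bound on it. Set $b_{n}'=y'$
and $a_{n}'=\delta-y'$. Since
\[
z_{k}'*a_{n}'=(z_{k}'-z_{k})-(z_{k}'*y'-z_{k}),
\]
Lemma \ref{lem:gauge} gives $\nu(z_{k}'*a_{n}')<\kappa^{1/2}+\varepsilon$.
The primed configuration thus has defect less than
$\eta+n(n+1)\varepsilon+n\kappa^{1/2}$. The claim follows if we choose first
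$\eta$, and then $\tau$ and $\varepsilon$, small enough.

Start from the empty configuration and apply the claim for $n=1,2,\ldots$.
An entry introduced at step $k$ subsequently moves by a total of less than
$\sum_{n>k}2^{-n+1}=2^{-k+1}$. It therefore converges, in $\ell^{p}(G)$ or
in $\ell^{q}(G)$ as appropriate. By (\ref{eq:birth}), the limits satisfy
conditions (2) and (3) of Lemma \ref{lem:quotient}. The defects tend to
zero, so the products appearing in them tend to zero uniformly by Lemma
\ref{lem:gauge}(2). By (\ref{eq:young}), these products also converge
uniformly to the products of the limits. This proves condition (1).
\end{proof}

We can now answer Gaboriau's question.

\begin{thm}\label{thm:main}
Let $G$ be a group and $1\le p<\infty$.
\begin{enumerate}
\item The space $\ell^{p}(G)$ has a thin exhaustion if and only if $G$ is
infinite and $p\notin\{1,2\}$.
\item If $p\notin\{1,2\}$ and $G$ has a subgroup which is infinite abelian
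or ICC, then $\ell^{p}(G)$ has exhaustions $(E_{n})$ and $(F_{n})$ such that
$E_{n}\cap F_{m}=\{0\}$ for all $n$ and $m$.
\end{enumerate}
\end{thm}

\begin{proof}
For (2), apply Proposition \ref{pro:system} to the subgroup, and extend the
resulting functions by zero to $G$. The hypotheses of Lemma
\ref{lem:quotient} remain valid. That lemma gives the conclusion, because
both sequences of subspaces increase.

The necessity in (1) is Proposition \ref{pro:positive}. For the sufficiency,
note that the exhaustion $(E_{n})$ in (2) is thin, since $F_{m}\ne\{0\}$ for
large $m$. By Lemma \ref{lem:dichotomy}, it remains to consider a group $G$
with a finite normal subgroup $Z$ such that $G/Z$ is ICC. Averaging over the
cosets of $Z$ defines a bounded idempotent $P$ on $\ell^{p}(G)$ which
commutes with left translations. Its range can be identified, equivariantly
and up to a constant factor in the norm, with $\ell^{p}(G/Z)$. By (2), this
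range has an exhaustion $(E_{n})$ and a nonzero invariant subspace $F$ with
$E_{n}\cap F=\{0\}$ for all $n$. The spaces $P^{-1}(E_{n})=E_{n}+\ker P$
form an exhaustion of $\ell^{p}(G)$, and each of them meets $F$ trivially.
\end{proof}

\begin{cor}
Let $G$ be infinite and $p\in(1,\infty)\setminus\{2\}$.
\begin{enumerate}
\item The algebra $\mathcal{W}_{p}(G)$ does not have the closability
property.
\item Suppose that a function $\dim$, from the invariant subspaces of
$\ell^{p}(G)$ to $[0,1]$, satisfies $\dim E_{n}\to1$ for every exhaustion
and $\dim E+\dim F\le1$ whenever $E\cap F=\{0\}$. Then $\dim F=0$ for some
$F\ne\{0\}$. If $G$ has an infinite abelian or ICC subgroup, there is no
such function at all.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Theorem \ref{thm:main}(1) and Lemma \ref{lem:link}.
The first assertion of (2) follows from $\dim F\le1-\dim E_{n}$, applied to
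a thin exhaustion. For the second, Theorem \ref{thm:main}(2) would give
$1\ge\dim E_{n}+\dim F_{n}\to2$.
\end{proof}

\section{Amenable Groups and Cohomology in Degree One\label{sec:amen}}

The preceding results rule out a proof of Gromov's vanishing statement
through a dimension with the properties just listed. In degree one we can
instead exhaust the group itself by well chosen finite sets.

Let $S$ be a finite symmetric generating set of $G$, with $e\notin S$. The
Cayley graph has edges $\{x,xs\}$ for $x\in G$ and $s\in S$, and left
translations are automorphisms of this graph. Denote by $|x|$ the word
length, by $B_{n}$ the ball $\{x:|x|\le n\}$, and by $V(n)$ its cardinality.
For $A\subset G$, let $\partial A$ be the set of edges with exactly one
endpoint in $A$. For disjoint sets $A$ and $A'$, let $e(A,A')$ be the number
of edges joining them. The group is amenable if and only if
$\inf|\partial A|/|A|=0$, the infimum being taken over nonempty finite sets.

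Orient the edges arbitrarily, and let $\nabla f$ be the function on edges
given by the differences of $f\colon G\to\mathbb{C}$. The first reduced
$\ell^{p}$-cohomology of $G$ is
\[
\overline{H}{}_{p}^{1}(G)=\{\nabla f:\|\nabla f\|_{p}<\infty\}\big/
\overline{\{\nabla g:g\in\CG\}},
\]
where the closure is taken in the $\ell^{p}$ norm.

We use the following consequence of \cite[Th\'eor\`eme 1]{CSC}. If $d>1$ and
$\inf_{n\ge1}V(n)/n^{d}>0$, then there is $c>0$ such that
\begin{equation}
|\partial A|\ge2c|A|^{\theta},\qquad\theta=1-1/d,\label{eq:iso}
\end{equation}
for all finite $A\subset G$. The next lemma finds F{\o}lner sets which
satisfy an inequality of this kind internally, with a uniform constant. The
device of passing to a subset which optimizes a corrected density comes from
the theory of sublinear expanders \cite{KS}. Optimal F{\o}lner sets were
used in a related way by Gournay and Le Coz \cite{GLC}.

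\begin{lem}\label{lem:folner}
Assume that $G$ is amenable and satisfies (\ref{eq:iso}), and set
$c_{1}=c(2-2^{\theta})/2$. For every $n$ there is a finite set
$\Omega\supset B_{n}$ such that
\begin{equation}
e(A,\Omega\setminus A)\ge c_{1}|A|^{\theta}\quad\text{whenever }
A\subset\Omega\text{ and }|A|\le|\Omega|/2.\label{eq:inner}
\end{equation}
\end{lem}

\begin{proof}
For a nonempty finite set $A$ put
$\psi(A)=(|\partial A|-c|A|^{\theta})/|A|$. By (\ref{eq:iso}),
\[
\frac{|\partial A|}{2|A|}\le\psi(A)\le\frac{|\partial A|}{|A|}.
\]
Amenability provides a set $A_{0}$ with $\psi(A_{0})<1/(2V(n))$. Let
$\Omega$ minimize $\psi$ among the nonempty subsets of $A_{0}$. Then
$|\partial\Omega|\,V(n)<|\Omega|$.

Let $A\subset\Omega$ with $0<|A|\le|\Omega|/2$, and set
$A'=\Omega\setminus A$. We have
\begin{align*}
2e(A,A')&=|\partial A|+|\partial A'|-|\partial\Omega|\\
&=|A|\psi(A)+|A'|\psi(A')-|\Omega|\psi(\Omega)
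+c\big(|A|^{\theta}+|A'|^{\theta}-|\Omega|^{\theta}\big)\\
&\ge c\big(|A|^{\theta}+|A'|^{\theta}-|\Omega|^{\theta}\big),
\end{align*}
by the minimality of $\psi(\Omega)$. The function
$t\mapsto(|A|+t)^{\theta}-t^{\theta}$ is decreasing and $|A'|\ge|A|$. Hence
$|\Omega|^{\theta}-|A'|^{\theta}\le(2^{\theta}-1)|A|^{\theta}$, and
(\ref{eq:inner}) follows.

Finally, a point $x\in\Omega$ with $xB_{n}\not\subset\Omega$ lies within
distance $n$ of the inner endpoint of an edge in $\partial\Omega$. There are
at most $|\partial\Omega|\,V(n)<|\Omega|$ such points. Thus
$xB_{n}\subset\Omega$ for some $x$, and $x^{-1}\Omega$ has the required
properties.
\end{proof}

The passage from (\ref{eq:inner}) to a Sobolev inequality is classical. We
include it to show that the constant does not depend on $\Omega$.

\begin{lem}\label{lem:sobolev}
Let $1<p<d$ and $r=pd/(d-p)$. There is a constant $K=K(p,d,c_{1},|S|)$ with
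the following property. If a nonempty finite set $\Omega$ satisfies
(\ref{eq:inner}), $f\colon G\to\mathbb{R}$, and $m$ is a median of $f$ on
$\Omega$, then
\[
\|f-m\|_{\ell^{r}(\Omega)}\le K\|\nabla f\|_{p}.
\]
\end{lem}

\begin{proof}
In this proof, norms are taken over the vertices of $\Omega$, or over the
edges with both endpoints in $\Omega$. Let $h\ge0$ be a function on $\Omega$
whose support has at most $|\Omega|/2$ elements. By Minkowski's inequality
and (\ref{eq:inner}),
\[
\|h\|_{1/\theta}\le\int_{0}^{\infty}|\{h>t\}|^{\theta}\,dt
\le\frac{1}{c_{1}}\int_{0}^{\infty}e(\{h>t\},\{h\le t\})\,dt
=\frac{1}{c_{1}}\|\nabla h\|_{1}.
\]
Apply this to $h^{\alpha}$, where $\alpha=p(d-1)/(d-p)>1$. Note that
$\alpha/\theta=(\alpha-1)q=r$ and
\[
|h(x)^{\alpha}-h(y)^{\alpha}|\le\alpha\big(h(x)^{\alpha-1}
+h(y)^{\alpha-1}\big)|h(x)-h(y)|.
\]
H\"older's inequality then gives
\[
\|h\|_{r}^{\alpha}\le2\alpha c_{1}^{-1}|S|^{1/q}\,\|h\|_{r}^{\alpha-1}
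\|\nabla h\|_{p}.
\]
Both $h=(f-m)_{+}$ and $h=(m-f)_{+}$ satisfy the condition on the support,
and $|\nabla h|\le|\nabla f|$ for both. The lemma follows by adding the two
resulting estimates.
\end{proof}

Once a function is known to have a limit at infinity, its class is shown to
be trivial by truncation, as in \cite{Go-bdry}. The case of slow growth in
the following proof is known \cite{Tessera}, and we include it for
completeness.

\begin{thm}\label{thm:gromov}
If $G$ is a finitely generated amenable group, then
$\overline{H}{}_{p}^{1}(G)=\{0\}$ for every $p\in(1,\infty)$.
\end{thm}

\begin{proof}
Let $\|\nabla f\|_{p}<\infty$. We may assume that $f$ is real valued. Fix
$d>p$.

Assume first that $V(2R)>2^{d}V(R)$ for all large powers $R$ of $2$. Then
$\inf V(n)/n^{d}>0$, so (\ref{eq:iso}) holds. Lemmas \ref{lem:folner} and
\ref{lem:sobolev} provide real numbers $m_{n}$ such that
\[
\|f-m_{n}\|_{\ell^{r}(B_{n})}\le K\|\nabla f\|_{p},\quad n\ge1.
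\]
In particular $|f(e)-m_{n}|\le K\|\nabla f\|_{p}$, so a subsequence of
$(m_{n})$ converges to some $m$. By Fatou's lemma, $f-m\in\ell^{r}(G)$. For
$\varepsilon>0$ the function
\[
f_{\varepsilon}=(f-m-\varepsilon)_{+}-(m-f-\varepsilon)_{+}
\]
therefore has finite support. We have $|\nabla f_{\varepsilon}|\le|\nabla f|$,
and $\nabla f_{\varepsilon}\to\nabla f$ on each edge as $\varepsilon\to0$.
By dominated convergence, $\|\nabla f_{\varepsilon}-\nabla f\|_{p}\to0$.

In the remaining case, $V(2R)\le2^{d}V(R)$ for arbitrarily large $R$. For
such $R$, let $m_{R}$ be the mean of $f$ on $B_{R}$. The triangle inequality
gives $\sum_{x}|f(x)-f(xt)|^{p}\le2|t|^{p}\|\nabla f\|_{p}^{p}$ for
$t\in G$. Hence, by Jensen's inequality,
\[
\sum_{x\in B_{R}}|f(x)-m_{R}|^{p}\le\frac{1}{V(R)}\sum_{t\in B_{2R}}
\sum_{x\in G}|f(x)-f(xt)|^{p}\le2^{d+1}(2R)^{p}\|\nabla f\|_{p}^{p}.
\]
Set $\chi_{R}(x)=\min\{1,2(1-|x|/R)_{+}\}$ and $g_{R}=\chi_{R}(f-m_{R})$.
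Then $g_{R}\in\CG$ and
\[
\|\nabla g_{R}\|_{p}\le\|\nabla f\|_{p}
+\frac{2}{R}|S|^{1/p}\|f-m_{R}\|_{\ell^{p}(B_{R})},
\]
which is bounded independently of $R$. Moreover, $\nabla g_{R}=\nabla f$ on
the edges within $B_{R/2}$. Thus $\nabla g_{R}\to\nabla f$ weakly in
$\ell^{p}$ along the chosen values of $R$. The weak and norm closures of a
linear manifold coincide, so the class of $\nabla f$ is zero in this case as
well.
\end{proof}

Both the level sets in Lemma \ref{lem:sobolev} and the truncation in the
last proof are operations on functions, with no evident counterpart for
cochains of higher degree. Our methods therefore leave Gromov's problem
unanswered in degrees two and above.

\begin{thebibliography}{99}

\bibitem{BDFP} H. Bercovici, R. G. Douglas, C. Foias, and C. Pearcy,
Confluent operator algebras and the closability property,
\emph{J. Funct. Anal.} \textbf{258} (2010), 4122--4153.

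\bibitem{BFP} H. Bercovici, C. Foias, and C. Pearcy, \emph{Dual algebras
with applications to invariant subspaces and dilation theory}, American
Mathematical Society, Providence, RI, 1985.

\bibitem{Brown} S. W. Brown, Some invariant subspaces for subnormal
operators, \emph{Integral Equations Operator Theory} \textbf{1} (1978),
310--333.

\bibitem{CG} J. Cheeger and M. Gromov, $L_{2}$-cohomology and group
cohomology, \emph{Topology} \textbf{25} (1986), 189--215.

\bibitem{CSC} T. Coulhon and L. Saloff-Coste, Isop\'erim\'etrie pour les
groupes et les vari\'et\'es, \emph{Rev. Mat. Iberoamericana} \textbf{9}
(1993), 293--314.

\bibitem{Go-dim} A. Gournay, Further properties of $\ell^{p}$ dimension,
arXiv:1202.5266.

\bibitem{Go-bdry} ---------, Boundary values, random walks, and
$\ell^{p}$-cohomology in degree one, \emph{Groups Geom. Dyn.} \textbf{9}
(2015), 1153--1184.

\bibitem{GLC} A. Gournay and C. Le Coz, Separation profile, isoperimetry,
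growth and compression, \emph{Ann. Inst. Fourier (Grenoble)} \textbf{73}
(2023).

\bibitem{Gromov} M. Gromov, \emph{Asymptotic invariants of infinite groups},
London Math. Soc. Lecture Note Ser. \textbf{182}, Cambridge University
Press, Cambridge, 1993.

\bibitem{Hayes} B. Hayes, An $l^{p}$-version of von Neumann dimension for
Banach space representations of sofic groups, \emph{J. Funct. Anal.}
\textbf{266} (2014), 989--1040.

\bibitem{Herz} C. Herz, Harmonic synthesis for subgroups, \emph{Ann. Inst.
Fourier (Grenoble)} \textbf{23} (1973), no. 3, 91--123.

\bibitem{KS} J. Koml\'os and E. Szemer\'edi, Topological cliques in graphs.
II, \emph{Combin. Probab. Comput.} \textbf{5} (1996), 79--90.

\bibitem{MP} N. Monod and H. D. Petersen, An obstruction to
$\ell^{p}$-dimension, \emph{Ann. Inst. Fourier (Grenoble)} \textbf{64}
(2014), 1363--1371; arXiv:1207.1199.

\bibitem{Neumann} B. H. Neumann, Groups covered by permutable subsets,
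\emph{J. London Math. Soc.} \textbf{29} (1954), 236--248.

\bibitem{Saeki} S. Saeki, The $L^{p}$-conjecture and Young's inequality,
\emph{Illinois J. Math.} \textbf{34} (1990), 614--627.

\bibitem{Tessera} R. Tessera, Vanishing of the first reduced cohomology with
values in an $L^{p}$-representation, \emph{Ann. Inst. Fourier (Grenoble)}
\textbf{59} (2009), 851--876.

\end{thebibliography}
\end{document}
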